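\documentclass[11pt]{article}

\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\High}{\mathrm{High}}

\title{A Shorter Road to the Throne:\\ Finding Kings with $n^{7/5+o(1)}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{king} of a tournament is a vertex with a directed path of length at most two to each of the other vertices. Since 2003, the best upper bound on the deterministic query complexity of finding a king has been $O(n^{3/2})$. Abboud, Grossman, Naor and Solomon extended this bound to three kings, and proved that four kings cost $\Omega(n^2)$ queries.

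We give a deterministic algorithm that finds $k\le 3$ kings with $n^{7/5+o(1)}$ queries. The bound is new already for a single king, for which the known lower bound is $\Omega(n^{4/3})$. It also lowers, for every fixed $d\ge 2$, the best exponent for finding a vertex that reaches all others in $d$ steps. The analysis rests on a new theorem about probability distributions on the vertices of a tournament.
\end{abstract}

\section{Introduction}

In a tournament on $n$ vertices, each pair of distinct vertices is joined by one directed edge. We write $u\to v$, and say that $u$ \emph{beats} $v$, when the edge points from $u$ to $v$. There may be no vertex that beats all the others, and the following is the classical substitute for such a winner.

\begin{definition}[King]
A vertex $v$ is a \emph{$d$-king} if every vertex is reachable from $v$ along a directed path with at most $d$ edges. A $2$-king is called a \emph{king}.
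\end{definition}

Kings always exist~\cite{Landau53}, and one can be found without looking at most of the tournament. Shen, Sheng and Wu~\cite{SSW03} showed that a deterministic algorithm can do so by inspecting $O(n^{3/2})$ edges, and that it must inspect $\Omega(n^{4/3})$. Abboud, Grossman, Naor and Solomon~\cite{AGNS24} considered the task of finding $k$ kings. They proved that $O(n^{3/2})$ deterministic queries still suffice for $k\le3$, whereas $k=4$ requires $\Omega(n^2)$ queries even with randomness. Their first open question asks for the true deterministic complexity of finding one king. As reported in November 2026~\cite{ILM26}, neither of the two bounds of~\cite{SSW03} had been improved.

\paragraph*{Model:} We work in the deterministic query model. An algorithm pays one unit to learn the direction of an edge, and all other computation is free. Our question is:

\begin{center}
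\textit{Can kings be found deterministically with polynomially fewer than $n^{3/2}$ queries?}
\end{center}

We show that they can, throughout the range $k\le 3$.

\subsection{Our Results}

Our main result lowers the exponent in the deterministic bounds of~\cite{SSW03,AGNS24} from $3/2$ to $7/5$.

\begin{theorem}\label{thm:main}
For $k\le3$ there is a deterministic algorithm that finds $k$ kings, or correctly reports that there are fewer than $k$, using $n^{7/5}\cdot 2^{O(\sqrt{\log n\log\log n})}$ queries.
\end{theorem}

The algorithm first finds a vertex that is almost a king. This part gives a trade-off that connects the exponents $4/3$ and $7/5$.

\begin{theorem}\label{thm:almost}
For $n^{-1/5}\le\gamma\le1$ there is a deterministic algorithm that makes $\gamma^{-1/3}n^{4/3+o(1)}$ queries and finds a vertex that reaches all but at most $\gamma n$ vertices within two steps.
\end{theorem}

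Ajtai, Feldman, Hassidim and Nelson~\cite{AFHN16} find a $d$-king with $O(n^{1+1/(6\cdot2^{d-3}-1)})$ queries and prove a lower bound of $\Omega(n^{1+1/(8\cdot 2^{d-3}-1)})$. Starting their recursion from Theorem~\ref{thm:main} turns the $6$ into a $7$.

\begin{theorem}\label{thm:dking}
For every fixed $d\ge2$, a $d$-king can be found deterministically with $n^{1+1/(7\cdot2^{d-3}-1)+o(1)}$ queries.
\end{theorem}

All three results depend on the following structural statement. Here $N[v]$ consists of $v$ and the vertices it beats.

\begin{theorem}[Crossing Theorem]\label{thm:crossing}
There is an absolute constant $C>0$ such that the following holds for all $n\ge16$, with
\[
\eps_n=\exp\bigl(-C\sqrt{\ln n\,\ln\ln n}\bigr).
\]
Take a tournament with at most $n$ vertices, and for each vertex $v$ let $P_v$ be any probability distribution on the vertices. Then there are vertices $u,v$, possibly equal, such that
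\[
P_u(N[v])>\eps_n\qquad\text{and}\qquad P_v(N[u])>\eps_n .
\]
\end{theorem}

The algorithm uses it as follows. We query the edges of a fixed sparse graph, and then select about $n^{4/5}$ candidates. Each candidate collects vertices that it has beaten, and thereby reaches their known out-neighbors in two steps. We apply the Crossing Theorem with $P_v$ uniform on the candidates that $v$ has not yet reached in this way. It supplies two candidates each of which would gain a lot by beating the other, so the query between them makes progress \emph{whatever the answer}. After about $n^{3/5}$ wins, a candidate reaches all but $n^{4/5}$ vertices of the tournament. We can then afford to compare every vertex it has collected with every vertex it misses, and this leads to a true king.

\subsection{Related Work}

The study of kings goes back to Landau~\cite{Landau53}, and Maurer~\cite{Maurer80} collects their basic properties. The bounds of~\cite{SSW03} were found independently by Ajtai et al.~\cite{AFHN16}, in the equivalent setting of finding a maximum with imprecise comparisons. With randomness, $O(n)$ queries suffice~\cite{MPSS24,AGNS24}. For quantum algorithms see~\cite{MPS23}, and for the harder problem of finding a strong king see~\cite{IM25}.

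The work closest to ours concerns vertices that reach a constant fraction of the tournament in two steps. Biswas, Jayapaul, Raman and Satti~\cite{BJRS22} achieved the fraction $\frac12$ with $O(n^{4/3})$ queries. Lachish, Reidl and Trehan~\cite{LRT22} achieved $\frac12+\frac2{17}$ with $\tilde O(n^{4/3})$ queries. They introduced the plan of querying a sparse \emph{template graph} and then working inside a small set chosen from the answers, and we follow this plan. Ismaili Alaoui, Lachish and Mande~\cite{ILM26} combined it with sparse regularity to achieve any fixed fraction $1-\gamma$ with $O_\gamma(n^{4/3})$ queries. For constant $\gamma$ their bound is better than Theorem~\ref{thm:almost} by a factor $n^{o(1)}$. To find an exact king we need two further things: $\gamma$ must be polynomially small, and the two-step paths must pass through few intermediate vertices.

The analysis in~\cite{ILM26} uses a theorem of Afek, Gafni and Linial~\cite{AGL19}: given a red and a blue tournament on the same vertices, some vertex reaches each of the others by a single edge, or by a red edge followed by a blue one. The Crossing Theorem for point masses $P_v$ is essentially a reformulation of their result. Our contribution is the case of arbitrary distributions, with a loss of only $n^{o(1)}$.

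\subsection{Open Problems}

We narrow the gap left by~\cite{SSW03}, but do not close it.

\begin{question}
Where between $4/3$ and $7/5$ is the exponent of the deterministic query complexity of finding a king?
\end{question}

Our bounds are on queries, not on running time. The template and the set of candidates are shown to exist by probabilistic arguments, and the algorithm finds them by exhaustive search.

\begin{question}
Can a king be found deterministically in time $o(n^{3/2})$ in the RAM model?
\end{question}

Remark~\ref{rem:tight} shows that $\eps_n$ has to be $O(1/\log n)$. A positive answer to the next question would give $\tilde O(n^{7/5})$ in Theorem~\ref{thm:main}.

\begin{question}
Does the Crossing Theorem hold with $\eps_n=1/\mathrm{polylog}(n)$?
\end{question}

\section{Preliminaries}

The input tournament has vertex set $V$, with $|V|=n$. Tournaments are nonempty. We assume that $n$ is larger than a suitable constant, since otherwise all edges can be queried.

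\begin{notation}
For a vertex $v$, let $N(v)=\{u: v\to u\}$, $N^c(v)=\{u:u\to v\}$ and $N[v]=N(v)\cup\{v\}$. A king of a set $W\subseteq V$ means a king of the tournament induced on $W$.
\end{notation}

For any vertices $u,v$, equal or not, at least one of $u\in N[v]$ and $v\in N[u]$ holds.

\subsubsection*{Probabilistic Tools}

We use three standard facts.
\begin{itemize}
\item \emph{Chernoff bound.} A sum of independent indicators with mean $\mu$ is below $\mu/2$ with probability at most $e^{-\mu/8}$.
\item \emph{Pinsker's inequality.} Distributions $\alpha,\beta$ at total variation distance $t$ satisfy $\mathrm{KL}(\alpha\|\beta)\ge2t^2$. Entropy and divergence are taken with natural logarithms.
\item \emph{Minimax theorem.} Let $\mathcal F$ be a nonempty family of subsets of a finite nonempty set $Z$, and let $t\ge0$. Either some distribution on $Z$ gives every member of $\mathcal F$ mass at most $t$, or there is a distribution on $\mathcal F$ under which each point of $Z$ is covered with probability greater than $t$.
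\end{itemize}

\subsection{Preliminary Results}

We will run the known algorithm on a small leftover set.

\begin{lemma}[\cite{SSW03}]\label{lem:ssw}
A king of an $n$-vertex tournament can be found deterministically with $O(n^{3/2})$ queries.
\end{lemma}

The next statement is the familiar pivot lemma~\cite{Maurer80,SSW03,AGNS24}, for a set of pivots.

\begin{lemma}[Pivot Lemma]\label{lem:pivot}
Let $c\in B\subseteq N[c]$, and let $W$ be the set of vertices outside $B$ that beat every member of $B$. If $W=\emptyset$ then $c$ is a king. Otherwise, every king of $W$ is a king.
\end{lemma}

\begin{proof}
Every vertex outside $W$ belongs to $B$ or is beaten by a member of $B$. It is therefore within two steps of $c$, and within two steps of each vertex of $W$.
\end{proof}

Our template is a random graph, as in~\cite{LRT22,ILM26}.

\begin{lemma}\label{lem:template}
Let $0<p\le1$ and $K=\lceil 32\ln n/p\rceil$. There is an undirected graph $G$ on $V$ with at most $pn^2$ edges in which any two disjoint sets $X,Y$, each of size at least $K$, are joined by at least $p|X||Y|/2$ edges.
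\end{lemma}

\begin{proof}
Include each edge independently with probability $p$. By Markov's inequality, there are more than $pn^2$ edges with probability less than $1/2$. The probability that some two disjoint $K$-sets are joined by fewer than $pK^2/2$ edges is at most $n^{2K}e^{-pK^2/8}\le n^{-2K}<1/2$. Take a graph for which neither event occurs. For larger $X$ and $Y$, average over their $K$-subsets.
\end{proof}

\section{The Complexity of Finding Up to Three Kings in the Query Model}\label{sec:algorithm}

In this section we derive Theorems~\ref{thm:main}, \ref{thm:almost} and~\ref{thm:dking} from the Crossing Theorem, which is proved in Section~\ref{sec:crossing}.

The algorithm has two parameters $p,\gamma\in(0,1]$. Set
\[
\eps=\eps_n,\qquad K=\lceil 32\ln n/p\rceil,\qquad L=\lceil 2K/\eps\rceil ,
\]
so that $L=O(\ln n/(\eps p))=n^{o(1)}/p$. The parameters will satisfy
\begin{equation}\label{eq:cond}
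\gamma n\ge 16L\ln n .
\end{equation}

\subsection{Finding an Almost-King with Few Intermediaries}

The algorithm starts by querying all edges of the graph $G$ from Lemma~\ref{lem:template}. Let $\Gamma(v)$ be the set of vertices that $v$ beats along edges of $G$, and for $B\subseteq V$ let
\[
U(B)=V\setminus\bigcup_{b\in B}\Gamma(b).
\]
These sets are now known for every $B$. The goal of this subsection is the following.

\begin{lemma}\label{lem:core}
Assume \eqref{eq:cond}. With $pn^2+O(L^2\ln n/\gamma)$ queries in total, a deterministic algorithm can find a vertex $c$ and a set $B$ such that
\[
c\in B\subseteq N[c],\qquad |B|\le L,\qquad |U(B)|\le\gamma n .
\]
\end{lemma}

\begin{proof}
We first choose the set of candidates. It is an $\eps$-net in the sense of Haussler and Welzl~\cite{HW87}, and we use it much as Clarkson~\cite{Clarkson95} uses a sample of constraints: a small solution that works on the sample fails on few other vertices.

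\begin{claim}\label{clm:sample}
There is a nonempty set $S\subseteq V$ of size $O(L\ln n/\gamma)$ such that every $B\subseteq V$ with $1\le|B|\le L$ and $|U(B)|>\gamma n$ satisfies $|U(B)\cap S|\ge L$.
\end{claim}

\begin{proof}
Put each vertex in $S$ independently with probability $16L\ln n/(\gamma n)$, which is at most $1$ by~\eqref{eq:cond}. If $|U(B)|>\gamma n$, then $|U(B)\cap S|$ has mean above $16L\ln n$, so it is below $L$ with probability at most $n^{-2L}$. There are at most $n^L$ sets $B$ to consider. Also, $|S|>48L\ln n/\gamma$ has probability at most $1/3$. Hence some outcome avoids all these events. If it is empty, add any vertex to it.
\end{proof}

The property in the claim depends only on the answers already received, so the algorithm can fix such a set $S$ with no further queries.

Each candidate $v\in S$ holds a set $B_v$, initially $\{v\}$. We write $U_v=U(B_v)\cap S$. Call $u\in S$ \emph{useful for $v$} if
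\[
|\Gamma(u)\cap U_v|\ \ge\ \frac{\eps p}{12}\,|U_v| .
\]
Usefulness changes as $B_v$ grows, and it can always be tested without queries. The algorithm runs the following loop.

\begin{center}
\fbox{\parbox{0.9\textwidth}{
While $|U_v|\ge L$ for every $v\in S$:
\begin{enumerate}
\item Choose distinct $u,v\in S$, each of which is useful for the other.
\item Query the edge between them. If $u\to v$, add $v$ to $B_u$. Otherwise add $u$ to $B_v$.
\end{enumerate}
Return a candidate $c$ with $|U_c|<L$, together with $B=B_c$.}}
\end{center}

\begin{claim}\label{clm:pair}
The pair required in Step 1 always exists.
\end{claim}

\begin{proof}
Suppose that at some point it does not. Then we can define an auxiliary tournament on $S$ in which an edge is directed from $v$ to $u$ only if $u$ is not useful for $v$. This tournament need not agree with the input. Write $N^*[v]$ for its closed out-neighborhoods. No $v$ is useful for itself, because $\Gamma(v)\cap U_v=\emptyset$ and $U_v\neq\emptyset$. Thus no member of $N^*[v]$ is useful for $v$.

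Apply Theorem~\ref{thm:crossing} to the auxiliary tournament, with $P_v$ uniform on $U_v$. We get $u,v$ such that the sets $X=U_u\cap N^*[v]$ and $Y=U_v\cap N^*[u]$ satisfy
\[
|X|>\eps|U_u|\ge2K,\qquad |Y|>\eps|U_v|\ge 2K .
\]
Choose disjoint subsets $X'\subseteq X$ and $Y'\subseteq Y$ of sizes $\lfloor|X|/2\rfloor$ and $\lfloor|Y|/2\rfloor$. (This is possible if we choose from the smaller set first.) Both have size at least $K$, and $|X|\le3|X'|$, $|Y|\le3|Y'|$.

A vertex $y\in Y'$ is not useful for $u$, so
\[
|\Gamma(y)\cap X'|\le|\Gamma(y)\cap U_u|<\frac{\eps p}{12}|U_u|<\frac p{12}|X|\le\frac p4|X'| .
\]
Hence fewer than $p|X'||Y'|/4$ edges of $G$ are directed from $Y'$ to $X'$ in the input. By symmetry, fewer than $p|X'||Y'|/4$ are directed from $X'$ to $Y'$. This contradicts Lemma~\ref{lem:template}.
\end{proof}

We now count the queries. In each iteration, the set $U_v$ of the winner $v$ loses at least an $\eps p/12$ fraction of its elements. If $v$ has won $a\ge1$ times, then just before its last win we had $1\le|U_v|\le n(1-\eps p/12)^{a-1}$. Therefore
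\[
|B_v|\le a+1\le 2+\frac{12\ln n}{\eps p}\le L .
\]
So the loop ends after at most $|S|L=O(L^2\ln n/\gamma)$ queries. The returned pair satisfies $c\in B\subseteq N[c]$ and $|B|\le L$. Since $|U(B)\cap S|<L$, Claim~\ref{clm:sample} gives $|U(B)|\le\gamma n$.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:almost} Restated]
For $n^{-1/5}\le\gamma\le1$, a vertex that reaches all but at most $\gamma n$ vertices within two steps can be found deterministically with $\gamma^{-1/3}n^{4/3+o(1)}$ queries.
\end{theorem}

\begin{proof}
Take $p=\gamma^{-1/3}n^{-2/3}$. Then $L=\gamma^{1/3}n^{2/3+o(1)}$ and $\gamma n/L\ge n^{1/5-o(1)}$, so \eqref{eq:cond} holds. Both terms in Lemma~\ref{lem:core} are at most $\gamma^{-1/3}n^{4/3+o(1)}$. The vertex $c$ reaches every vertex outside $U(B)$ within two steps.
\end{proof}

\subsection{From an Almost-King to Kings}

\begin{theorem}[Theorem~\ref{thm:main} Restated]
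For $k\le3$, a deterministic algorithm can find $k$ kings, or correctly report that there are fewer, with $O(n^{7/5}\ln^3n/\eps_n^2)=n^{7/5}\cdot2^{O(\sqrt{\log n\log\log n})}$ queries.
\end{theorem}

\begin{proof}
We begin with $k=1$. Take $p=n^{-3/5}$ and $\gamma=n^{-1/5}$. Then $L=O(n^{3/5}\ln n/\eps)$ and \eqref{eq:cond} holds. Obtain $c$ and $B$ from Lemma~\ref{lem:core}.

Let $W$ be the set of vertices outside $B$ that beat all of $B$. A vertex outside $U(B)$ loses to some member of $B$, so $W\subseteq U(B)$. We determine $W$ by querying all edges between $B$ and $U(B)\setminus B$. If $W$ is empty we output $c$. Otherwise we output a king of $W$, found by Lemma~\ref{lem:ssw}. By Lemma~\ref{lem:pivot} the output is a king. As $|W|\le|U(B)|\le n^{4/5}$, the number of queries is at most
\[
n^{7/5}+O(n^{1/5}L^2\ln n)+n^{4/5}L+O(n^{6/5})=O(n^{7/5}\ln^3n/\eps^2).
\]

For $k=2,3$ we use the reduction of~\cite{AGNS24}. Find a king $k_1$, and learn $N^c(k_1)$ with $n-1$ queries. If this set is empty, no other vertex reaches $k_1$, and $k_1$ is the only king. Otherwise find a king $k_2$ of $N^c(k_1)$. The set $N^c(k_2)$ is nonempty because $k_1$ reaches $k_2$. Learn this set and find a king $k_3$ of it. Lemma~\ref{lem:pivot}, with $B=\{k_1\}$ and with $B=\{k_2\}$, shows that $k_2$ and $k_3$ are kings. The three vertices are distinct since $k_3\to k_2\to k_1$.
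\end{proof}

\begin{theorem}[Theorem~\ref{thm:dking} Restated]
Fix $d\ge2$ and let $a_d=7\cdot2^{d-3}-1$. A $d$-king can be found deterministically with $n^{1+1/a_d+o(1)}$ queries.
\end{theorem}

\begin{proof}
Since $a_2=5/2$, the case $d=2$ is Theorem~\ref{thm:main}. For $d\ge3$ we recurse on a dominating set as in~\cite{AFHN16}, building the set as in~\cite{BJRS22}.

Let $s=\lceil n^{1/a_d}\rceil$. While at least $2s$ vertices remain, query all edges among $2s$ of them. One of these beats at least $s$ others. Put it in a set $D$, and remove it together with $s$ vertices that it beats. At the end, add the remaining vertices to $D$. This takes $O(ns)$ queries, and $|D|\le n/s+2s=O(n/s)$.

Every vertex outside $D$ loses to a member of $D$, so a $(d-1)$-king of $D$ is a $d$-king of the tournament. From $a_d=2a_{d-1}+1$ we get $(1-1/a_d)(1+1/a_{d-1})=1+1/a_d$, and the bound follows by induction.
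\end{proof}

\section{The Crossing Theorem}\label{sec:crossing}

Consider first the case where each $P_v$ is concentrated on one vertex $f(v)$. Following $f$ around one of its cycles gives a walk $v_0,v_1,\dots,v_m$ with $v_m\in N[v_0]$. Move one token forward from $v_0$ and another backward from $v_m$. At the start, the second token is in the closed out-neighborhood of the first, and at the end the roles are reversed. So for some $i$ we have both $v_{m-i}\in N[v_i]$ and $v_{i+1}\in N[v_{m-i-1}]$. Then $v_i$ and $v_{m-i-1}$ are the required pair.

General distributions pose two difficulties. We need a substitute for the cycle, which Section~\ref{sec:return} provides. Its length may be polynomial in $n$, so a union bound over its steps would only give a polynomially small $\eps_n$. Section~\ref{sec:chain} shows that errors accumulate far more slowly than the union bound suggests.

Throughout this section $n\ge16$, and
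\[
\ell=\ln n,\qquad h=\lceil8\ell\rceil,\qquad \theta=\frac1{4h^3}.
\]

\subsection{Forcing a Walk to Return}\label{sec:return}

\begin{lemma}[Return Lemma]\label{lem:return}
In the setting of Theorem~\ref{thm:crossing}, there are a vertex $v$, an integer $1\le m<2^h$, and vertex sets $A_0,\dots,A_m$ such that $A_0=\{v\}$, $A_m\subseteq N[v]$, and
\[
P_x(A_{i+1})\ge\theta\qquad\text{for all }0\le i<m\text{ and }x\in A_i .
\]
\end{lemma}

\begin{proof}
For $0\le j\le h$, partition $\{0,\dots,2^h-1\}$ into \emph{level-$j$ blocks} of $2^j$ consecutive integers. Define a distribution $\lambda$ on pairs $s<t$ as follows. Choose $j\in\{1,\dots,h\}$ uniformly, and then a uniform level-$j$ block. Choose $s$ uniformly from its first half and, independently, $t$ uniformly from its second half.

We first show that no sequence of vertices can keep climbing at all scales. The proof is an entropy version of a known argument that a long sequence nearly repeats itself at a random scale (compare~\cite{Drucker13,FKT17}).

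\begin{claim}\label{clm:entropy}
Every sequence of vertices $x_0,\dots,x_{2^h-1}$ satisfies $\Pr_{(s,t)\sim\lambda}\bigl[x_t\in N[x_s]\bigr]\ge1/8$.
\end{claim}

\begin{proof}
For a block of level at least $1$, let $\alpha$ and $\beta$ be the empirical distributions of the vertices in its two halves. Put $\mu=(\alpha+\beta)/2$, $\nu=\min(\alpha,\beta)$ and $\omega=\sum_x\nu(x)$. Each of $\alpha,\beta$ is at total variation distance $(1-\omega)/2$ from $\mu$. Writing $H$ for entropy, Pinsker's inequality gives
\[
H(\mu)-\frac{H(\alpha)+H(\beta)}2=\frac{\mathrm{KL}(\alpha\|\mu)+\mathrm{KL}(\beta\|\mu)}2\ge\frac{(1-\omega)^2}2 .
\]
Average this over the blocks of each level, and sum over the levels. The left side telescopes to the entropy of the empirical distribution of the whole sequence, which is at most $\ell\le h/8$. So for the random block in the definition of $\lambda$ we have $\E[(1-\omega)^2]\le1/4$, and hence $\E[\omega]\ge1/2$.

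Given the block, the probability that $x_t\in N[x_s]$ is at least
\[
\sum_x\sum_{y\in N[x]}\nu(x)\nu(y)\ge\frac{\omega^2}2 .
\]
Finally, $\E[\omega^2]/2\ge1/8$.
\end{proof}

For a vertex set $E$ let $F(E)=\{x:P_x(E)\ge\theta\}$. If $v\in F^m(N[v])$ for some $v$ and some $1\le m<2^h$, then the lemma holds with $A_i=F^{m-i}(N[v])$ for $i\ge1$. Assume, then, that
\begin{equation}\label{eq:noreturn}
v\notin F^m(N[v])\qquad\text{for all $v$ and all }1\le m<2^h .
\end{equation}
We construct, one vertex at a time, a sequence that violates Claim~\ref{clm:entropy}.

\emph{Safe pairs.} Once $x_s$ has been chosen, define for $s<t<2^h$ and $s\le i\le t$
\[
D_{s,t}(i)=F^{t-i}(N[x_s]).
\]
The pair $(s,t)$ is \emph{safe at time $i$} if $x_i\notin D_{s,t}(i)$. By~\eqref{eq:noreturn} it is safe at time $s$. It is safe at time $t$ exactly when $x_t\notin N[x_s]$. If it is safe at a time $i<t$, then $P_{x_i}(D_{s,t}(i+1))<\theta$. By a union bound, any collection of at most $1/\theta$ such pairs can be kept safe at time $i+1$ by a suitable choice of $x_{i+1}$.

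\emph{Selecting the pairs to protect.} A \emph{dyadic interval} is an interval $[q2^j,(q+1)2^j]\subseteq[0,2^h-1]$ with integers $q$ and $0\le j<h$. For every pair $s<t$, fix a decomposition of $[s,t]$ into at most $2h$ consecutive dyadic intervals.

Let $I=[a,b]$ be a dyadic interval, and suppose that $x_0,\dots,x_a$ have been chosen. Let $\mathcal C_I$ be the set of pairs whose decomposition contains $I$ and which are safe at time $a$. These pairs have $s\le a$, so their sets $D_{s,t}(b)$ are already determined. Call a vertex $z$ \emph{bad for $I$} if
\[
\lambda\bigl(\{(s,t)\in\mathcal C_I: z\in D_{s,t}(b)\}\bigr)>\frac{\lambda(\mathcal C_I)}{32h}.
\]
We select at most $4h^2$ pairs of $\mathcal C_I$ whose sets $D_{s,t}(b)$ together contain all bad vertices. If $\lambda(\mathcal C_I)=0$, there are no bad vertices and we select nothing. Otherwise, draw $4h^2$ pairs independently from $\lambda$ conditioned on $\mathcal C_I$. A fixed bad vertex is missed with probability less than $e^{-h/8}\le1/n$, so a suitable selection exists.

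\emph{The sequence.} Start from any $x_0$. Having chosen $x_i$, make the selections for all dyadic intervals that start at $i$. Then choose $x_{i+1}$ so that every pair selected for a dyadic interval containing $[i,i+1]$ stays safe. There are at most $h$ such intervals, and hence at most $4h^3=1/\theta$ such pairs. By induction all of them are safe at time $i$, so this choice is possible.

For each $I=[a,b]$, the selected pairs are safe at time $b$, so $x_b$ is not bad for $I$. Now suppose that $(s,t)$ is unsafe at time $t$, and let $I=[a,b]$ be the first interval of its decomposition at whose right endpoint it is unsafe. Then $(s,t)\in\mathcal C_I$ and $x_b\in D_{s,t}(b)$. Each pair lies in at most $2h$ of the sets $\mathcal C_I$, so
\[
\Pr_{(s,t)\sim\lambda}\bigl[x_t\in N[x_s]\bigr]\le\sum_I\frac{\lambda(\mathcal C_I)}{32h}\le\frac{2h}{32h}=\frac1{16}.
\]
This contradicts Claim~\ref{clm:entropy}.
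\end{proof}

\subsection{Errors Accumulate Slowly}\label{sec:chain}

Tournaments play no role in this subsection. All matrices have entries in $\{0,1\}$, with at least one row and one column. The next definition describes one move of the two tokens.

\begin{definition}\label{def:step}
Let $M$ be a matrix with rows $X$ and columns $Y$, and let $M'$ have rows $X'$ and columns $Y'$. We write $M\preceq_\eta M'$ if there are a distribution $P_x$ on $X'$ for each $x\in X$, and a distribution $Q_{y'}$ on $Y$ for each $y'\in Y'$, such that for all $x\in X$ and $y'\in Y'$,
\[
Q_{y'}\bigl(\{y:M(x,y)=1\}\bigr)\le\eta\qquad\text{or}\qquad P_x\bigl(\{x':M'(x',y')=0\}\bigr)\le\eta .
\]
\end{definition}

Point masses show that $M\preceq_\eta M$ for every $\eta\ge0$. For $\eta\ge1$ the relation holds between any two matrices. For $\eta<1$ it fails when $M$ is all ones and $M'$ is all zeros.

To compose many such steps, we need a fact about a single walk. A \emph{layered walk} consists of disjoint finite sets $Z_0,\dots,Z_R$ and, for each $i<R$ and $z\in Z_i$, a distribution $P_z$ on $Z_{i+1}$. An \emph{$\eta$-obstacle} $\Phi$ assigns to each such $z$ a set $\Phi(z)\subseteq Z_{i+1}$ with $P_z(\Phi(z))\le\eta$. A \emph{path} is a sequence $z_0,\dots,z_R$ with $z_i\in Z_i$. It \emph{hits} $\Phi$ if $z_{i+1}\in\Phi(z_i)$ for some $i$.

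\begin{definition}
A set $E\subseteq Z_R$ is \emph{$\eta$-attainable} from $z_0\in Z_0$ if there is a distribution on paths that start at $z_0$ and end in $E$, under which every fixed $\eta$-obstacle is hit with probability less than $1/2$.
\end{definition}

\begin{lemma}[Steering Lemma]\label{lem:steer}
Suppose that $Z_R=E_1\cup\dots\cup E_r$ and $4\eta(R+r\ln r)<1/2$. Then for each $z_0\in Z_0$, some $E_j$ is $\eta$-attainable from $z_0$.
\end{lemma}

Conditioning the walk to end in its most likely set would give the bound $\eta Rr$ on the hitting probability. The lemma replaces this product by a sum. Its proof uses a truncated form of Doob's $h$-transform.

\begin{proof}
We define, from the last layer backward, weights $w_1(z),\dots,w_r(z)\in[0,1]$ with $\sum_jw_j(z)\ge1$. On $Z_R$, let $w_j$ be the indicator of $E_j$.

Let $z\in Z_i$, and suppose that the weights are defined on $Z_{i+1}$. Let $\tau_j=\tau_j(z)$ be the largest number for which the set
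\[
\High_j=\{z'\in Z_{i+1}:w_j(z')\ge\tau_j\}
\]
has $P_z$-mass at least $1/(2r)$. By maximality, $P_z(\{z':w_j(z')>\tau_j\})<1/(2r)$. So the set
\[
\Low=\{z'\in Z_{i+1}:w_j(z')\le\tau_j\text{ for all }j\}
\]
has $P_z$-mass at least $1/2$. Let $P_z^j$ be $P_z$ conditioned on $\Low\cup\High_j$. Then
\begin{equation}\label{eq:tilt}
P_z^j\le2P_z\ \text{ pointwise},\qquad P_z^j(\High_j)\ge\frac1{2r}.
\end{equation}
Define
\[
w_j(z)=\E_{z'\sim P_z^j}\bigl[\min(w_j(z'),\tau_j)\bigr].
\]
The function being averaged equals $w_j$ on $\Low$, and takes its maximum value $\tau_j$ on $\High_j$. Hence $w_j(z)\ge\E_{z'\sim P_z}[w_j(z')\mid z'\in\Low]$. Since $\Low$ does not depend on $j$, summing gives $\sum_jw_j(z)\ge1$, as required.

Now fix $j$ with $w_j(z_0)\ge1/r$. Generate a path from $z_0$ by moving from $z$ to $z'$ with probability $P_z^j(z')\rho_z(z')$, where
\[
\rho_z(z')=\frac{\min(w_j(z'),\tau_j(z))}{w_j(z)} .
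\]
These probabilities sum to $1$. The path visits only points with $w_j>0$, so it is well defined and ends in $E_j$.

Let $\Delta_z=\E_{P_z^j}[\rho_z\ln\rho_z]$, with $0\ln0=0$. This is the expected value of $\ln\rho_z(z')$ in the move from $z$. Along every generated path, $\prod_{i<R}\rho_{z_i}(z_{i+1})\le w_j(z_R)/w_j(z_0)\le r$. Taking logarithms and expectations,
\begin{equation}\label{eq:budget}
\E\Bigl[\sum_{i<R}\Delta_{z_i}\Bigr]\le\ln r .
\end{equation}

The function $\psi(t)=t\ln t-t+1$ satisfies $\psi(t)\ge\max(0,t-2)$ for all $t\ge0$. Since $\rho_z$ has mean $1$ under $P_z^j$, we have $\Delta_z=\E_{P_z^j}[\psi(\rho_z)]$. The maximum $\rho_z^*$ of $\rho_z$ is attained on all of $\High_j$, so \eqref{eq:tilt} gives $\Delta_z\ge\psi(\rho_z^*)/(2r)$. Thus
\[
\rho_z^*\le2+2r\Delta_z .
\]
Let $\Phi$ be an $\eta$-obstacle. By~\eqref{eq:tilt}, the move from $z$ lands in $\Phi(z)$ with probability at most $2\eta\rho_z^*\le4\eta(1+r\Delta_z)$. Summing over the steps and using~\eqref{eq:budget}, the path hits $\Phi$ with probability at most $4\eta(R+r\ln r)<1/2$.
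\end{proof}

In the next lemma the resulting error does not depend on the number $R$ of steps.

\begin{lemma}[Composition Lemma]\label{lem:compose}
Let $M_0\preceq_\eta M_1\preceq_\eta\dots\preceq_\eta M_R$ be matrices with at most $n$ rows and at most $n$ columns, where $0<\eta R\le1/20$. Then $M_0\preceq_{\eta'}M_R$ for $\eta'=40\ell^2\eta$.
\end{lemma}

\begin{proof}
We may assume $\eta'<1$. Let $X_i$ and $Y_i$ be the rows and columns of $M_i$, regarded as disjoint for different $i$. The distributions in Definition~\ref{def:step} form two layered walks: a \emph{row walk} through $X_0,\dots,X_R$, and a \emph{column walk} through $Y_R,\dots,Y_0$. Below, ``attainable'' means $\eta$-attainable.

\begin{claim}
For each $x\in X_0$ there is a distribution $\tilde P_x$ on $X_R$ such that every set $E$ with $\tilde P_x(E)>\eta'$ is attainable from $x$. Likewise, for each $y\in Y_R$ there is a distribution $\tilde Q_y$ on $Y_0$ such that every set $E'$ with $\tilde Q_y(E')>\eta'$ is attainable from $y$.
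\end{claim}

\begin{proof}
The two statements have the same proof. Suppose that no such $\tilde P_x$ exists. By the minimax theorem, there is a distribution on the sets not attainable from $x$ that covers each point of $X_R$ with probability greater than $\eta'$. Draw
\[
\lceil\ell/\eta'\rceil\le\frac{2\ell}{\eta'}=\frac1{20\eta\ell}
\]
sets independently from it. A fixed point is missed with probability less than $e^{-\ell}=1/n$, so some outcome covers $X_R$. A minimal subcover consists of $r\le\min\{n,1/(20\eta\ell)\}$ sets, none of them attainable. But $4\eta(R+r\ln r)\le\frac15+\frac15<\frac12$, which contradicts Lemma~\ref{lem:steer}.
\end{proof}

We show that these distributions witness $M_0\preceq_{\eta'}M_R$. If they do not, there are $x_0\in X_0$ and $y_R\in Y_R$ such that
\[
E=\{x\in X_R:M_R(x,y_R)=0\}\qquad\text{and}\qquad E'=\{y\in Y_0:M_0(x_0,y)=1\}
\]
are attainable from $x_0$ and from $y_R$, respectively. Draw a row path $x_0,\dots,x_R$ ending in $E$ and a column path $y_R,\dots,y_0$ ending in $E'$, independently, from the distributions that attainability provides.

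Each path defines an $\eta$-obstacle for the other walk. For $i<R$, $x\in X_i$ and $y\in Y_{i+1}$:
\begin{itemize}
\item let $\Phi(x)=\{x'\in X_{i+1}:M_{i+1}(x',y_{i+1})=0\}$ if this set has $P_x$-mass at most $\eta$, and $\Phi(x)=\emptyset$ otherwise;
\item let $\Psi(y)=\{y'\in Y_i:M_i(x_i,y')=1\}$ if this set has $Q_y$-mass at most $\eta$, and $\Psi(y)=\emptyset$ otherwise.
\end{itemize}
The obstacle $\Phi$ depends only on the column path, so the row path hits it with probability less than $1/2$. Similarly, the column path hits $\Psi$ with probability less than $1/2$. Fix an outcome in which neither happens.

We have $M_0(x_0,y_0)=1$ and $M_R(x_R,y_R)=0$. So for some $i$, $M_i(x_i,y_i)=1$ and $M_{i+1}(x_{i+1},y_{i+1})=0$. Definition~\ref{def:step}, applied to $x_i$ and $y_{i+1}$, now shows that $y_i\in\Psi(y_{i+1})$ or $x_{i+1}\in\Phi(x_i)$. This is a contradiction.
\end{proof}

We apply the Composition Lemma repeatedly. Set
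\[
J=\bigl\lceil\sqrt{\ell/\ln\ell}\,\bigr\rceil,\qquad R=2^{\lceil h/J\rceil},\qquad \eta_n=\frac1{R\,(40\ell^2)^J}.
\]
Then $\ln(1/\eta_n)=O(h/J+J\ln\ell)=O(\sqrt{\ell\ln\ell})$.

\begin{lemma}\label{lem:chain}
Let $1\le m\le2^h$. There is no chain $M_0\preceq_{\eta_n}M_1\preceq_{\eta_n}\dots\preceq_{\eta_n}M_m$ of matrices with at most $n$ rows and at most $n$ columns in which $M_0$ is all ones and $M_m$ is all zeros.
\end{lemma}

\begin{proof}
Suppose there is one. As $R^J\ge2^h$, we can repeat the last matrix until the chain has exactly $R^J$ steps. In one round, we split the chain into runs of $R$ steps and replace each run by a single step, using Lemma~\ref{lem:compose}. After $j$ rounds there are $R^{J-j}$ steps, each with parameter $\eta_n(40\ell^2)^j$. For $j<J$ this parameter times $R$ is at most $1/(40\ell^2)\le1/20$, so the next round is allowed. After $J$ rounds we obtain $M_0\preceq_{1/R}M_m$, which is impossible since $R\ge2$.
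\end{proof}

\subsection{Completing the Proof}

Since $\ln(1/(\theta\eta_n))=O(\sqrt{\ell\ln\ell})$, we can choose the constant $C$ so that $\eps_n\le\theta\eta_n$ for all $n\ge16$. It therefore suffices to prove the following.

\begin{theorem}[Theorem~\ref{thm:crossing} Restated]
For every tournament with at most $n$ vertices and all distributions $P_v$ on its vertices, there are $u,v$, possibly equal, with $P_u(N[v])>\theta\eta_n$ and $P_v(N[u])>\theta\eta_n$.
\end{theorem}

\begin{proof}
Suppose instead that
\begin{equation}\label{eq:nocross}
\min\{P_x(N[y]),\,P_y(N[x])\}\le\theta\eta_n\qquad\text{for all vertices }x,y.
\end{equation}
Take $v$ and $A_0,\dots,A_m$ from Lemma~\ref{lem:return}. By induction on $i$, every $A_i$ is nonempty. Let $M_i$ be a matrix with rows $A_i$ and columns $A_{m-i}$, defined as follows. The matrix $M_0$ is all ones. For $i\ge1$, set $M_i(x,y)=1$ if and only if $x\to y$.

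Because $A_0=\{v\}$ and $A_m\subseteq N[v]$, the matrix $M_m$ is all zeros. For the same reason, the following implications hold for every $i$, including $i=0$:
\[
M_i(x,y)=1\ \Longrightarrow\ y\in N[x],\qquad\qquad M_i(x,y)=0\ \Longrightarrow\ x\in N[y].
\]

Fix $i<m$. To a row $x\in A_i$ of $M_i$, assign $P_x$ conditioned on $A_{i+1}$, the rows of $M_{i+1}$. To a column $y\in A_{m-i-1}$ of $M_{i+1}$, assign $P_y$ conditioned on $A_{m-i}$, the columns of $M_i$. Each conditioning event has probability at least $\theta$. So for the pair $x,y$, the two quantities in Definition~\ref{def:step} are at most $P_y(N[x])/\theta$ and $P_x(N[y])/\theta$. By~\eqref{eq:nocross}, one of them is at most $\eta_n$.

Thus $M_i\preceq_{\eta_n}M_{i+1}$ for all $i<m$, contradicting Lemma~\ref{lem:chain}.
\end{proof}

\begin{remark}\label{rem:tight}
The theorem is false with a constant in place of $\eps_n$. On the vertex set $\mathbb Z_3^r$, let $u\to v$ if $v_j=u_j+1$ at the first coordinate $j$ where $u$ and $v$ differ. Let $P_u$ be the distribution obtained by subtracting $1$ from a uniformly random coordinate of $u$. If $v\in N[u]$, then a sample from $P_u$ beats $v$, unless the changed coordinate is the first one where $u$ and $v$ differ. Hence $\min\{P_u(N[v]),P_v(N[u])\}\le1/r=1/\log_3n$ for all $u,v$.
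\end{remark}

\begin{thebibliography}{AFHN16}

\bibitem[AFHN16]{AFHN16}
M.~Ajtai, V.~Feldman, A.~Hassidim and J.~Nelson.
Sorting and selection with imprecise comparisons.
\emph{ACM Transactions on Algorithms}, 12(2), 2016. arXiv:1501.02911.

\bibitem[AGL19]{AGL19}
Y.~Afek, E.~Gafni and N.~Linial.
A king in every two consecutive tournaments.
arXiv:1910.09684, 2019.

\bibitem[AGNS24]{AGNS24}
A.~Abboud, T.~Grossman, M.~Naor and T.~Solomon.
From donkeys to kings in tournaments.
In \emph{ESA}, 2024. arXiv:2410.10475.

\bibitem[BJRS22]{BJRS22}
A.~Biswas, V.~Jayapaul, V.~Raman and S.~R.~Satti.
Finding kings in tournaments.
\emph{Discrete Applied Mathematics}, 2022.

\bibitem[Cla95]{Clarkson95}
K.~L.~Clarkson.
Las Vegas algorithms for linear and integer programming when the dimension is small.
\emph{Journal of the ACM}, 42(2), 1995.

\bibitem[Dru13]{Drucker13}
A.~Drucker.
High-confidence predictions under adversarial uncertainty.
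\emph{ACM Transactions on Computation Theory}, 5(3), 2013.

\bibitem[FKT17]{FKT17}
U.~Feige, T.~Koren and M.~Tennenholtz.
Chasing ghosts: competing with stateful policies.
\emph{SIAM Journal on Computing}, 46(1), 2017.

\bibitem[HW87]{HW87}
D.~Haussler and E.~Welzl.
$\varepsilon$-nets and simplex range queries.
\emph{Discrete \& Computational Geometry}, 2, 1987.

\bibitem[ILM26]{ILM26}
Z.~Ismaili Alaoui, O.~Lachish and N.~S.~Mande.
A king for almost everyone.
arXiv:2611.03838, 2026.

\bibitem[IM25]{IM25}
Z.~Ismaili Alaoui and N.~S.~Mande.
Hardness of finding kings and strong kings.
In \emph{FSTTCS}, 2025. arXiv:2504.19386.

\bibitem[Lan53]{Landau53}
H.~G.~Landau.
On dominance relations and the structure of animal societies: III. The condition for a score structure.
\emph{Bulletin of Mathematical Biophysics}, 15, 1953.

\bibitem[LRT22]{LRT22}
O.~Lachish, F.~Reidl and C.~Trehan.
When you come at the king you best not miss.
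In \emph{FSTTCS}, 2022. arXiv:2209.12082.

\bibitem[Mau80]{Maurer80}
S.~B.~Maurer.
The king chicken theorems.
\emph{Mathematics Magazine}, 53(2), 1980.

\bibitem[MPS23]{MPS23}
N.~S.~Mande, M.~Paraashar and N.~Saurabh.
Randomized and quantum query complexities of finding a king in a tournament.
In \emph{FSTTCS}, 2023. arXiv:2308.02472.

\bibitem[MPSS24]{MPSS24}
N.~S.~Mande, M.~Paraashar, S.~Sanyal and N.~Saurabh.
On the communication complexity of finding a king in a tournament.
arXiv:2402.14751, 2024.

\bibitem[SSW03]{SSW03}
J.~Shen, L.~Sheng and J.~Wu.
Searching for sorted sequences of kings in tournaments.
\emph{SIAM Journal on Computing}, 32(5), 2003.

\end{thebibliography}

\end{document}
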